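\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{prop*}{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\U}{\mathbb U}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\WF}{\mathrm{WF}_p}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\eq}{\mathrm{eq}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Autf}{Autf}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\ac}{ac}
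\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\GL}{GL}

\title[Invariant types and the Witt vectors with Frobenius]{Density of invariant types and imaginaries in the Witt vectors with Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fraction field of the Witt vectors over $\mathbb F_p^{\alg}$, with its valuation and its Frobenius automorphism, eliminates imaginaries once sorts for lattices are added. Definable types are not dense over codes in this theory. We show that invariant types are dense over algebraic closures of codes, and that this suffices. We also show that the Frobenius is needed: the underlying valued field does not eliminate imaginaries in the geometric sorts, even weakly.
\end{abstract}

\maketitle

\section*{Introduction}

Haskell, Hrushovski and Macpherson \cite{HHM06} proved that algebraically closed valued fields eliminate imaginaries in the \emph{geometric sorts}. For a discrete valuation these amount to the field itself and the spaces of lattices. Hrushovski, Martin and Rideau \cite{HMR18} proved the same for $\Q_p$. This paper concerns the basic valued difference field of mixed characteristic. Fix a prime $p$, let $W$ be the ring of Witt vectors over $\mathbb F_p^{\alg}$, and let $\sigma$ be the Witt Frobenius. We write $\WF$ for the theory of $(W[1/p],W,\sigma)$. B\'elair, Macintyre and Scanlon \cite{BMS07} axiomatized this theory and described its definable sets. To our knowledge, the description of its imaginaries has remained open.

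We follow the plan used by Brouette, Cubides Kovacsics and Point \cite{BCP19} for closed ordered differential fields, which rests on a criterion of Hrushovski \cite{Hru14}. In a definable set $X$ one builds, one coordinate at a time, a type that is canonical over a code $c(X)$ for $X$. The type is determined by the types of its jets in the language without the operator, so it can be coded by objects of that simpler language. In \cite{BCP19}, canonical means definable. For $\WF$ this is too much to ask, because the fixed field of $\sigma$ is $\Q_p$ (Remark \ref{rem:notdef}). We use invariant types instead. The induction on coordinates then takes the following form (see Proposition \ref{prop:jets}), where $\U$ is a monster model and $\Autf(\U/A)$ is the group of Lascar strong automorphisms over $A$.

\begin{prop*}
Let $\U$ be any expansion of a non-trivially valued field and let $Z$ be a minimal non-empty closed $\Autf(\U/A)$-invariant set of global types. Then all types in $Z$ contain the same quantifier-free formulas of the language of valued fields.
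\end{prop*}

In $\WF$ the valuation on the jets need not determine a type, but it does after suitable coordinates are adjoined. This gives an analogue of the strong density theorem of \cite{BCP19}. Below, $\dim_\sigma$ is the transformal transcendence degree.

\begin{mainthm}\label{thm:A}
In $\WF$, every type over a set $A=\acl^{\eq}(A)$ has an $A$-invariant global extension. Every non-empty definable set $X\subseteq\U^n$ contains an $\acl^{\eq}(c(X))$-invariant global type $q$ with $\dim_\sigma(q)=\dim_\sigma(X)$.
\end{mainthm}

The types we construct are controlled by definable modules over the valuation ring, although they need not be definable themselves. From this we obtain our main result.

\begin{mainthm}\label{thm:B}
For every prime $p$, the theory $\WF$ eliminates imaginaries in the field sort together with the sorts $S_n=\GL_n(\U)/\GL_n(\cO)$, $n\geq1$, where $\cO$ is the valuation ring. No constants are needed.
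\end{mainthm}

One might expect the same statement to hold, more easily, without $\sigma$. It is false.

\begin{mainthm}\label{thm:C}
The theory of the valued field $W[1/p]$ does not weakly eliminate imaginaries in the geometric sorts, even after all elements of $W[1/p]$ are named.
\end{mainthm}

The closest earlier work is that of Hils and Rideau-Kikuchi \cite{HR21}. They eliminate imaginaries in the geometric sorts for existentially closed multiplicative valued difference fields of equicharacteristic zero. For finitely ramified henselian fields such as $W[1/p]$, they prove weak elimination relative to the imaginaries of the value group and of certain modules over the residue rings. Theorem \ref{thm:C} shows that these additional imaginaries cannot all be made geometric, and Theorem \ref{thm:B} shows that they become geometric when $\sigma$ is added. The later classification by Rideau-Kikuchi and Vicar\'ia \cite{RV23} is for equicharacteristic zero. Theorem \ref{thm:B} also implies the theorem of \cite{HMR18} for $\Q_p$ (Remark \ref{rem:Qp}), which we do not use.

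Several other ideas are borrowed. Choosing balls along a sequence of jets goes back to Rideau \cite{Rid19} and to \cite{HR21}. Invariant types are used in place of definable ones in \cite{HMR18}. Types are coded through modules of polynomials in \cite{Hru14,Joh20}, and our treatment of finite sets adapts that of Johnson \cite{Joh20}. Minimal flows of automorphism groups on type spaces are studied in \cite{KPR18}. The imaginary in Theorem \ref{thm:C} is a coset of the graph of a homomorphism, as in the analytic examples of \cite{HHM13}.

\medskip

Section \ref{sec:prelim} collects background and gives a condition under which a type is determined by its jets. The Proposition and Theorem \ref{thm:A} are proved in Section \ref{sec:types}, Theorem \ref{thm:B} in Section \ref{sec:EI}, and Theorem \ref{thm:C} in Section \ref{sec:pure}.

\section{Preliminaries}\label{sec:prelim}

Let $\U$ be a sufficiently saturated and strongly homogeneous expansion of a non-trivially valued field, with the field as its only sort. We write $v$ for the valuation, $\cO$ for the valuation ring, $\Gamma$ for the value group and $\res:\cO\to k$ for the residue map. Parameter sets are small subsets of $\U^{\eq}$. Tuples of variables may be infinite, but are small. A \emph{global type} is an element of the Stone space $S_x(\U)$, and its realizations are taken in an elementary extension of $\U$. An object is \emph{$A$-invariant} if it is fixed by $\Aut(\U/A)$.

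\subsection{Codes and the geometric sorts}

A \emph{code} for a definable set $X$ is a tuple $c(X)$ from $\U^{\eq}$ that is fixed by exactly those automorphisms which stabilize $X$. A \emph{lattice} in $\U^n$ is a free $\cO$-submodule of rank $n$, and $S_n$ is the sort of lattices in $\U^n$. We call the field sort and the sorts $S_n$ \emph{geometric}, and we write $\G(A)$ for the set of elements of $A$ in these sorts.

The geometric sorts of \cite{HHM06} also contain the cosets $a+\mathfrak m\Lambda$, where $\Lambda\in S_n$, $a\in\Lambda$ and $\mathfrak m$ is the maximal ideal. When $\mathfrak m=p\cO$, such a coset is coded by the lattice that $(a+p\Lambda)\times\{1\}$ generates. So the two conventions are equivalent in Theorems \ref{thm:B} and \ref{thm:C}.

Imaginaries are \emph{weakly eliminated} in the geometric sorts if for every $e\in\U^{\eq}$ there is a finite geometric tuple $d$ from $\acl^{\eq}(e)$ with $e\in\dcl^{\eq}(d)$. They are \emph{eliminated} if $d$ can always be taken from $\dcl^{\eq}(e)$.

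\subsection{Groups of automorphisms}

Let $A$ be a parameter set. The group $\Autf(\U/A)$ is generated by the groups $\Aut(\U/N)$, where $N$ ranges over the small models containing $A$. It is normal in $\Aut(\U/A)$. Throughout, $G$ denotes one of the two groups $\Autf(\U/A)$ and $\Aut(\U/A)$.

\begin{definition}
We call $G$ \emph{connected} if no proper subgroup of finite index in $G$ contains $\Aut(\U/N)$ for a small model $N$ containing $A$.
\end{definition}

\begin{lemma}\label{lem:autf}
Let $H\leq G$ have finite index and contain $\Aut(\U/N_0)$ for a small model $N_0$ containing $A$. Then $H$ contains $\Autf(\U/A)$. In particular, $\Autf(\U/A)$ is connected.
\end{lemma}

\begin{proof}
Let $b$ enumerate $N_0$. For $g,g'\in G$ put $gb\sim g'b$ if $gH=g'H$. This is a well-defined $G$-invariant equivalence relation on the orbit $Gb$, with finitely many classes.

Let $N$ be a small model containing $A$ and let $h\in\Aut(\U/N)$. Take a global coheir of $\tp(b/N)$ and a Morley sequence $b_1,b_2,\dots$ of it over $N\cup b\cup hb$. Both $b,b_1,b_2,\dots$ and $hb,b_1,b_2,\dots$ are $N$-indiscernible, so their terms lie in $Gb$. Two of the $b_i$ are equivalent. Since $\sim$ is $\Aut(\U/N)$-invariant, we get $b\sim b_1\sim hb$. Hence $h\in H$.
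\end{proof}

We need two known results. First, suppose that equality of Lascar strong types over $A$ is type-definable for tuples of every small length. Then $\Aut(\U/A)/\Autf(\U/A)$ is a compact Hausdorff group, and its identity component is the image of $\Aut(\U/\acl^{\eq}(A))$ \cite{CLPZ01,LP01}. Second, every compact connected Hausdorff group is divisible \cite{Myc58}. The first half of the next proof is a standard argument; compare \cite[Section 2]{HP11}.

\begin{lemma}\label{lem:aut}
Suppose that $A=\acl^{\eq}(A)$ and that every type over $A$ has an $\Autf(\U/A)$-invariant global extension. Then $\Aut(\U/A)$ is connected.
\end{lemma}

\begin{proof}
Let $b$ be a small tuple and $f\in\Autf(\U/A)$. Let $q$ be an $\Autf(\U/A)$-invariant extension of $\tp(b/A)$ and $N$ a small model containing $A$. After moving $q$ and $N$ by an element of $\Aut(\U/A)$, we may assume that $b\models q|N$. Then $fb\models q|fN$, and $q$ is invariant over both $N$ and $fN$. Let $I$ be a Morley sequence of $q$ over $N\cup fN\cup b\cup fb$. The sequences $(b,I)$ and $(fb,I)$ are then both $A$-indiscernible.

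Thus two tuples $b,b'$ have the same Lascar strong type over $A$ exactly when $(b,I)$ and $(b',I)$ are $A$-indiscernible for some infinite sequence $I$. This condition is type-definable. So $\Aut(\U/A)/\Autf(\U/A)$ is compact and connected, hence divisible, and it has no proper subgroup of finite index. Now apply Lemma \ref{lem:autf}.
\end{proof}

\subsection{Discs}

Let $F$ be a non-trivially valued field and $\Omega$ a large saturated algebraically closed valued field containing it. By a \emph{ball} we mean here an open or closed ball of $\Omega$ with center in $F^{\alg}$ and radius in the value group of $F^{\alg}$, or a point of $F^{\alg}$. Recall that $\Omega$ eliminates quantifiers, and that the type of an element over $F^{\alg}$ is determined by the balls containing it (see \cite{HHM06}).

Let $D$ be the profinite group of valued field automorphisms of $F^{\alg}$ over $F$. A ball has finitely many $D$-conjugates. They have the same radius, so they are pairwise disjoint. We call their union an \emph{$F$-disc}. Each $F$-disc is quantifier-free definable over $F$. Viewed as a family of formulas, the family of $F$-discs depends only on the valued field $F$, so it is permuted by the automorphisms of $F$.

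\begin{lemma}\label{lem:discs}
Any two $F$-discs are nested or disjoint. Two elements of $\Omega$ that lie in the same $F$-discs have the same type over $F$.
\end{lemma}

\begin{proof}
If two discs meet, then a ball of one contains a ball of the other, and the inclusion passes to the unions of conjugates.

Let $t,t'$ lie in the same discs, and let $\mathcal C,\mathcal C'$ be the chains of balls containing them. For $B\in\mathcal C$ the set $\{\tau\in D:t'\in\tau B\}$ is closed and non-empty, and it decreases with $B$. By compactness, $\tau\mathcal C\subseteq\mathcal C'$ for some $\tau\in D$. If $B'\in\mathcal C'$, then some conjugate $B$ of $B'$ lies in $\mathcal C$. The conjugate balls $\tau B$ and $B'$ both contain $t'$, so they are equal. Hence $\tau\mathcal C=\mathcal C'$, and $\tau$ sends $\tp(t/F^{\alg})$ to $\tp(t'/F^{\alg})$.
\end{proof}

\subsection{The Witt vectors with Frobenius}

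In this subsection $\U\models\WF$. Thus $k$ is algebraically closed, $\Gamma$ is a $\Z$-group with least positive element $v(p)$, and $\sigma$ preserves $v$ and induces $t\mapsto t^p$ on $k$. A \emph{$\sigma$-polynomial} in $x=(x_i)_i$ is a polynomial in the terms $\sigma^j(x_i)$, $j\geq0$.

For a global type $q$ in finitely many variables, $\dim_\sigma(q)$ is the largest length of a subtuple of $a\models q$ at which no non-zero $\sigma$-polynomial over $\U$ vanishes. For a non-empty definable set $X$, we let $\dim_\sigma(X)$ be the maximum of $\dim_\sigma(q)$ over the global types $q$ in $X$.

On $W[1/p]$ define $\ac_n(t)=p^{-v(t)}t \bmod p^n$ and $\ac_n(0)=0$. These maps are $\emptyset$-definable. Indeed, the subgroup $p^{\Z}(1+p^n\Z_p)$ has finite index $m$ in $\Q_p^\times$. It is therefore a finite union of cosets of $(\Q_p^\times)^m$ with integer representatives, and so it is $\emptyset$-definable in the fixed field. For any $y$ in this subgroup with $v(y)=v(t)$ we have $\ac_n(t)=t/y\bmod p^n$. We thus get maps $\ac_n:\U\to\cO/p^n\cO$.

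\begin{fact}[{\cite{BMS07}; see also \cite{Rid17}}]\label{fact:QE}
Modulo $\WF$, every formula $\varphi(x)$ without parameters is equivalent to a Boolean combination of formulas of the forms
\[
P_1(x)=0,\qquad \psi\bigl(v(P_1(x)),\dots,v(P_m(x))\bigr),\qquad \chi\bigl(\ac_n(P_1(x)),\dots,\ac_n(P_m(x))\bigr).
\]
Here the $P_i$ are $\sigma$-polynomials over $\Z$, $\psi$ is a Presburger formula (read as false if some $P_i(x)$ is zero), and $\chi$ is a formula of the difference ring $\cO/p^n\cO$.
\end{fact}

The residue rings can be reduced to the residue field by means of the operator
\[
\delta(u)=\frac{\sigma(u)-u^p}{p}
\]
of Joyal and Buium \cite{Joy85,Bui05}, which maps $\cO$ to $\cO$. The following lemma is well known.

\begin{lemma}\label{lem:delta}
The map $u\mapsto(\res\delta^i(u))_{i<n}$ induces a bijection $\cO/p^n\cO\to k^n$. Under this bijection the ring operations and $\sigma$ become polynomial maps over $\mathbb F_p$.
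\end{lemma}

\begin{proof}
For $r\geq1$ and $u,s\in\cO$ we have $(u+p^rs)^p\equiv u^p\bmod p^{r+1}$. Hence $\delta(u+p^rs)=\delta(u)+p^{r-1}s'$ with $s'\equiv s^p\bmod p$. So replacing $u$ by $u+p^rs$ leaves $\res\delta^i(u)$ unchanged for $i<r$, and adds $\res(s)^{p^r}$ to $\res\delta^r(u)$. As $k$ is perfect, the first claim follows by induction on $n$.

Both $\delta(u\pm w)$ and $\delta(uw)$ are integer polynomials in $u,w,\delta(u),\delta(w)$, and $\sigma$ commutes with $\delta$. The second claim follows by iteration.
\end{proof}

The \emph{jet type} of a global type $q(x)$ is the set of pairs $(P,Q)$ of $\sigma$-polynomials over $\U$ such that $q$ contains $v(P(x))\leq v(Q(x))$. It records the quantifier-free valued field type of $(\sigma^j(a))_{j\geq0}$ over $\U$, for $a\models q$. We write $\U\langle a\rangle$ for the field that this sequence generates over $\U$.

\begin{definition}
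Let $q$ be a global type and $a\models q$. A coordinate $y$ of $a$ is \emph{normalized} if $\ac_n(y)=1$ for all $n$. We call $q$ \emph{full} if for every $\sigma$-polynomial $P$ over $\U$ with $P(a)\neq0$ we have $v(P(a))=v(cy)$, where $c\in\U^\times$ and $y$ is either $1$ or a normalized coordinate of $a$.
\end{definition}

\begin{lemma}\label{lem:determined}
Let $q(x)$ be full and let $q'(x)$ be a global type with the same jet type. Suppose that each coordinate that is normalized for $q$ has the same type over $\emptyset$ in $q$ and in $q'$. Then $q=q'$.
\end{lemma}

\begin{proof}
Let $a\models q$ and $a'\models q'$. There is an isomorphism of valued fields $\iota:\U\langle a\rangle\to\U\langle a'\rangle$ over $\U$ that sends $a$ to $a'$ and commutes with $\sigma$, hence with $\delta$. We check that $a$ and $a'$ satisfy the same formulas of the three forms in Fact \ref{fact:QE}, where the $P_i$ now have coefficients in $\U$. For equations this is clear. When $P_i(a)\neq0$, use fullness to write $P_i(a)=c_iy_iu_i$ with $u_i\in\U\langle a\rangle$ of value $0$. Then $P_i(a')=c_i\,\iota(y_i)\,\iota(u_i)$, and $\iota(y_i)$ has the same type over $\emptyset$ as $y_i$.

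The truth value of a Presburger formula depends only on linear inequalities and on the classes of its arguments modulo integers. The inequalities are preserved by $\iota$. The classes of $v(P_i(a))=v(c_i)+v(y_i)$ are determined by $c_i$ and $\tp(y_i/\emptyset)$. This settles the second form.

For the third form, choose $c_i'\in\cO$ congruent to $\ac_n(c_i)$ modulo $p^n$. Put $w_i=c_i'u_i$, and put $w_i=0$ if $P_i(a)=0$. Then $\ac_n(P_i(a))$ and $\ac_n(P_i(a'))$ are the classes of $w_i$ and $\iota(w_i)$ modulo $p^n$. By Lemma \ref{lem:delta} and quantifier elimination for algebraically closed fields, $\chi$ amounts to a Boolean combination of polynomial equations over $\mathbb F_p$ in the elements $\res\delta^j(w_i)$. These are preserved by the isomorphism of residue fields induced by $\iota$.
\end{proof}

\section{Invariant types}\label{sec:types}

We first make the jet type invariant, and then adjoin coordinates until the jet type determines the whole type. A \emph{$G$-flow} is a non-empty closed $G$-invariant subset of some $S_x(\U)$. By compactness and Zorn's lemma, every $G$-flow contains a minimal one.

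\subsection{One coordinate at a time}

Here $\U$ is any expansion of a non-trivially valued field.

\begin{lemma}\label{lem:laminar}
Suppose that $G$ is connected and that $Z$ is a minimal $G$-flow. Let $\mathcal B$ be a $G$-invariant family of clopen subsets of $Z$, any two of which are nested or disjoint. Then $\mathcal B\subseteq\{\emptyset,Z\}$.
\end{lemma}

\begin{proof}
Let $B\in\mathcal B$ be non-empty. By minimality its translates cover $Z$. Choose a cover by translates $B_1,\dots,B_r$ with $r$ least. These sets are pairwise disjoint. A translate that properly contained $B_1$ would meet, and hence contain, another $B_j$, contradicting the choice of $r$. So $B_1$ is maximal among the translates. As $G$ permutes the translates transitively, all of them are maximal. Each translate meets some $B_i$ and therefore equals it.

Thus the stabilizer of $B$ has index $r$ in $G$. It contains $\Aut(\U/N)$ for any small model $N$ containing $A$ and the parameters of a formula that defines $B$ in $Z$. Since $G$ is connected, $r=1$ and $B=Z$.
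\end{proof}

\begin{proposition}\label{prop:jets}
Suppose that $G$ is connected and that $Z\subseteq S_x(\U)$ is a minimal $G$-flow. Let $f_1,\dots,f_n$ be $\emptyset$-definable functions of $x$ with values in the field. For $a\models q\in Z$, the quantifier-free valued field type of $(f_1(a),\dots,f_n(a))$ over $\U$ does not depend on $q$.
\end{proposition}

\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. By the induction hypothesis, the valued field $F=\U(f_1(a),\dots,f_{n-1}(a))$, with its marked generators, does not depend on $q\in Z$. Since $Z$ is $G$-invariant, each $g\in G$ extends to an automorphism $g_F$ of the valued field $F$ that fixes these generators.

For an $F$-disc $C$, let $B_C$ be the set of $q\in Z$ such that $f_n(a)\in C$ for $a\models q$. As $C$ is quantifier-free definable over $F$, the set $B_C$ is cut out of $Z$ by a formula over $\U$. So it is clopen. Moreover $gB_C=B_{g_F(C)}$ for $g\in G$, and any two of these sets are nested or disjoint by Lemma \ref{lem:discs}. By Lemma \ref{lem:laminar}, each $B_C$ is $\emptyset$ or $Z$. Hence the set of $F$-discs containing $f_n(a)$ does not depend on $q$. By Lemma \ref{lem:discs}, neither does the quantifier-free type of $f_n(a)$ over $F$.
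\end{proof}

Together with Lemma \ref{lem:autf}, this gives the Proposition of the introduction.

\subsection{Completing the type}

From here to the end of Section \ref{sec:EI}, $\U\models\WF$.

\begin{proposition}\label{prop:full}
Suppose that $G$ is connected and let $Z\subseteq S_x(\U)$ be a $G$-flow. Then there is a full $G$-invariant global type, in a tuple of variables extending $x$, whose restriction to $x$ lies in $Z$.
\end{proposition}

\begin{proof}
We construct tuples $x=x^0\subseteq x^1\subseteq\cdots$ and minimal $G$-flows $Z_i\subseteq S_{x^i}(\U)$ such that restriction maps $Z_{i+1}$ into $Z_i$. Let $Z_0$ be any minimal $G$-flow contained in $Z$.

Suppose that $Z_i$ is given. By Proposition \ref{prop:jets}, its members share one jet type, which is therefore $G$-invariant. Let $a$ realize a member of $Z_i$. For each finite list $\mu=(m_0,\dots,m_r)$ of distinct $\sigma$-monomials in $x^i$, consider the affine space of $\sigma$-polynomials
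\[
V_\mu=m_0+\U m_1+\dots+\U m_r.
\]
Let $V_\mu^*$ be the set of $P\in V_\mu$ such that $P(a)\neq0$ and $v(Q(a))\leq v(P(a))$ for all $Q\in V_\mu$. This set depends only on the jet type, so it is $G$-invariant. For each $\mu$ with $V^*_\mu\neq\emptyset$, adjoin to $x^i$ a new variable $y_\mu$ subject to the conditions
\[
v(y_\mu)=v(P(x^i))\quad(P\in V_\mu^*),\qquad \ac_n(y_\mu)=1\quad(n\geq1).
\]
This defines $x^{i+1}$. For every $n$, each element of the value group is the value of an element $y$ with $\ac_n(y)=1$. So the conditions are consistent with each member of $Z_i$. The types that satisfy them and restrict to a member of $Z_i$ thus form a $G$-flow. Let $Z_{i+1}$ be a minimal $G$-flow inside it.

We claim that if $P$ is a $\sigma$-polynomial in $x^i$ with $P(a)\neq0$, then $v(P(a))\in v(y_\mu)+\Gamma$ for some $\mu$. Among the $\sigma$-polynomials $Q$ in $x^i$ with $v(Q(a))\in v(P(a))+\Gamma$, choose one with the fewest monomials. Let $\mu$ list these monomials, and rescale $Q$ so that $Q\in V_\mu$. If some $Q'\in V_\mu$ had $v(Q'(a))>v(Q(a))$, then $Q-Q'$ would have the same value at $a$ as $Q$ and fewer monomials. So $Q\in V_\mu^*$, which proves the claim.

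Let $Z_\omega$ be the set of global types in $\bigcup_ix^i$ whose restriction to $x^i$ lies in $Z_i$ for all $i$. It is $G$-invariant, and it is non-empty by compactness. Its members are full by the claim, and they share one jet type. They also have the same restriction to $\emptyset$, since a formula without parameters defines a $G$-invariant clopen set and each $Z_i$ is minimal. By Lemma \ref{lem:determined}, $Z_\omega$ consists of a single type. This type is as required.
\end{proof}

\begin{proposition}\label{prop:acl}
If $A=\acl^{\eq}(A)$, then the conclusion of Proposition \ref{prop:full} holds for $G=\Aut(\U/A)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:autf}, Proposition \ref{prop:full} applies to $\Autf(\U/A)$. The global extensions of a type over $A$ form a flow for this group, so one of them is $\Autf(\U/A)$-invariant. By Lemma \ref{lem:aut}, $\Aut(\U/A)$ is connected.
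\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For the first statement, apply Proposition \ref{prop:acl} to the set of global extensions of the given type. For the second, let $A=\acl^{\eq}(c(X))$ and apply it to the set of global types $q$ in $X$ with $\dim_\sigma(q)=\dim_\sigma(X)$. This set is non-empty and $A$-invariant. It is closed, being a finite union of closed sets, one for each subtuple of length $\dim_\sigma(X)$.
\end{proof}

\begin{remark}\label{rem:notdef}
The type in the second statement cannot always be taken definable. By Fact \ref{fact:QE}, the structure induced on the fixed field is that of the valued field $\Q_p$. Let $X$ be a coset of $\Z_p$ in $\Q_p$, both interpreted in $\U$. Every ball of $X$ splits into $p$ smaller ones, so a definable type in $X$ yields a definable chain of balls with no least element. Such a chain has a unique common point, since this first-order property holds in the standard model.

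Suppose that each coset $X$ contained an $\acl^{\eq}(c(X))$-definable type. Then each would contain a point algebraic over its code. By compactness, some definable subset of $\Q_p$ would meet each coset in a non-empty finite set. This subset would be countably infinite, whereas infinite definable subsets of $\Q_p$ have interior.
\end{remark}

\section{Elimination of imaginaries}\label{sec:EI}

To use the types of Section \ref{sec:types}, we show that a full $A$-invariant type is already invariant over $\G(A)$. We first prove this for modules.

\begin{lemma}\label{lem:defmodules}
Every definable $\cO$-submodule $\Lambda$ of $\U^m$ has a code in the geometric sorts.
\end{lemma}

\begin{proof}
Let $V$ be the span of $\Lambda$ and $V_0$ the largest linear subspace contained in $\Lambda$. A torsion-free module of finite rank over the complete discrete valuation ring $W$ is the direct sum of a divisible module and a free module \cite{Kap69}. So in the standard model $\Lambda/V_0$ is a lattice in $V/V_0$. For each definable family of modules this is a first-order statement, so it holds in $\U$.

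The reduced echelon bases of $V$ and $V_0$ code these spaces. They also determine an isomorphism of $V/V_0$ with some $\U^r$. These two bases, together with the image of $\Lambda/V_0$ in $S_r$ if $r>0$, form a code for $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:invmodules}
Let $A=\dcl^{\eq}(A)$. Every $A$-invariant $\cO$-submodule $\Lambda$ of $\U^m$ is $\G(A)$-invariant.
\end{lemma}

\begin{proof}
Among any $m+1$ vectors of $\U^m$, one is an $\cO$-linear combination of the others: divide a linear relation by a coefficient of least value. So the module generated by a non-empty set $Y\subseteq\U^m$ is
\[
\langle Y\rangle=\{c_1u_1+\dots+c_mu_m: c_i\in\cO,\ u_i\in Y\}.
\]
Let $u\in\Lambda$ and $r=\tp(u/A)$. By invariance, $\langle r(\U)\rangle\subseteq\Lambda$. By the displayed formula and saturation,
\[
\langle r(\U)\rangle=\bigcap_{\varphi\in r}\langle\varphi(\U)\rangle.
\]
Each module on the right is $A$-definable, hence $\G(A)$-definable by Lemma \ref{lem:defmodules}. Thus $\Lambda$ is a union of $\G(A)$-invariant sets.
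\end{proof}

\begin{lemma}\label{lem:codes}
Let $A=\dcl^{\eq}(A)$. Every full $A$-invariant global type $q$ is $\G(A)$-invariant.
\end{lemma}

\begin{proof}
Let $a\models q$. For $y$ equal to $1$ or to a normalized coordinate of $a$, consider the following $\cO$-modules of $\sigma$-polynomials over $\U$:
\[
\Lambda_y=\{P:v(P(a))\geq v(y)\},\qquad I=\{P:P(a)=0\}.
\]
Automorphisms of $\U$ act on $\sigma$-polynomials through their coefficients, and these modules are $A$-invariant. Applying Lemma \ref{lem:invmodules} to their intersections with the span of each finite set of monomials, we see that they are $\G(A)$-invariant.

Since $v(p)$ is the least positive value, $v(P(a))=v(cy)$ holds exactly when $c^{-1}P\in\Lambda_y\setminus p\Lambda_y$. By fullness, $v(P(a))\leq v(Q(a))$ therefore holds if and only if either $Q\in I$, or there are $y$ as above and $c\in\U^\times$ with
\[
c^{-1}P\in\Lambda_y\setminus p\Lambda_y\quad\text{and}\quad c^{-1}Q\in\Lambda_y.
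\]
So the jet type of $q$ is $\G(A)$-invariant. If $\tau\in\Aut(\U/\G(A))$, then $q$ and $\tau q$ have the same jet type and the same restriction to $\emptyset$. By Lemma \ref{lem:determined}, they are equal.
\end{proof}

It remains to code finite sets. For this we use generic types of lattices. By Lemma \ref{lem:delta}, there is a global type $\eta_N$ in $\cO^N$ such that, for $a\models\eta_N$, the elements
\[
\res\delta^j(a_i)\qquad(1\leq i\leq N,\ j\geq0)
\]
are algebraically independent over $k$. Since $\sigma(u)=u^p+p\delta(u)$, every $\sigma$-polynomial $P$ over $\U$ can be rewritten as a polynomial in the $\delta^j(x_i)$. By the independence, $v(P(a))$ is the least value of a coefficient of the rewritten polynomial. So the independence condition determines the jet type, and the value group of $\U\langle a\rangle$ is $\Gamma$. In particular $\eta_N$ is full. It has no normalized coordinates, so it is unique by Lemma \ref{lem:determined}.

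By Lemma \ref{lem:delta}, an element of $\GL_N(\cO)$ acts on $(\cO/p^n\cO)^N\cong k^{nN}$ by a polynomial map over $k$ with a polynomial inverse. Hence it preserves $\eta_N$. For a lattice $\Lambda=g\cO^N$ we may therefore define $\eta_\Lambda$ as the image of $\eta_N$ under $g$. The assignment $\Lambda\mapsto\eta_\Lambda$ commutes with automorphisms of $\U$ and with invertible linear maps.

\begin{lemma}\label{lem:finite}
Every finite subset $E$ of a finite product of geometric sorts has a code in the geometric sorts.
\end{lemma}

\begin{proof}
Let $A=\dcl^{\eq}(c(E))$. Write $E=\{d_1,\dots,d_r\}$ and $d_i=(c_i,\Lambda_{i1},\dots,\Lambda_{il})$, where $c_i$ is a tuple from $\U$ and $\Lambda_{ij}\in S_{n_j}$. Put
\[
\Lambda_i=\Lambda_{i1}^{n_1}\times\dots\times\Lambda_{il}^{n_l},\qquad \Lambda=\Lambda_1\times\dots\times\Lambda_r,
\]
and let $(b_1,\dots,b_r)\models\eta_\Lambda$. A matrix over the valuation ring whose entries have algebraically independent residues is invertible over that ring. So $b_i$ consists of a basis of each $\Lambda_{ij}$, and $d_i$ is the value of a fixed $\emptyset$-definable function at $z_i=(c_i,b_i)$.

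Let $z$ be the tuple of coefficients of the polynomial
\[
\prod_{i=1}^r\Bigl(Y_0-\sum_{s\geq1}z_{is}Y_s\Bigr),
\]
where the $z_{is}$ are the coordinates of $z_i$. Then $z$ codes $\{z_1,\dots,z_r\}$, so $c(E)=h(z)$ for some $\emptyset$-definable function $h$. Let $q=\tp(z/\U)$.

An automorphism over $A$ permutes the $d_i$. It therefore sends $\tp(z_1,\dots,z_r/\U)$ to the type of a permutation of $(z_1,\dots,z_r)$. Hence $q$ is $A$-invariant. It is full, because the value group of $\U\langle z\rangle$ is $\Gamma$. By Lemma \ref{lem:codes}, every automorphism over $\G(A)$ fixes $q$. As $q$ contains the formula $h(x)=c(E)$, such an automorphism fixes $c(E)$. Thus $c(E)$ is interdefinable with a finite tuple from $\G(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $e\in\U^{\eq}$ and $A=\acl^{\eq}(e)$. Choose a $\emptyset$-definable map $f$ on some $\U^n$ that has $e$ in its image. The global types containing $f(x)=e$ form an $\Aut(\U/A)$-flow. By Proposition \ref{prop:acl}, some full $A$-invariant type $q$, possibly in more variables, contains this formula. By Lemma \ref{lem:codes}, every automorphism over $\G(A)$ fixes $q$, and hence fixes $e$. So $e\in\dcl^{\eq}(d)$ for a finite tuple $d$ from $\G(A)$.

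The set $E$ of conjugates of $d$ over $e$ is finite, and $e$ is a code for it. By Lemma \ref{lem:finite}, $e$ is interdefinable with a finite geometric tuple.
\end{proof}

\begin{remark}\label{rem:Qp}
Let $e$ be an imaginary of the fixed field and $d$ a geometric code for it in $\WF$. The map $\sigma$ is an automorphism of $\U$ that fixes $e$, so it fixes $d$. A $\sigma$-stable lattice has a basis over the fixed field: this holds in the standard model by Lang's theorem, and it is a first-order statement. Hence $d$ comes from the geometric sorts of the fixed field. By Fact \ref{fact:QE}, the $\emptyset$-definable relations on the fixed field are those of the valued field $\Q_p$. We thus recover elimination of imaginaries for $\Q_p$ \cite{HMR18}.
\end{remark}

\section{The Witt vectors without Frobenius}\label{sec:pure}

In this section $K=W[1/p]$ carries only its valued field structure. Consider the additive group
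\[
H=\{(t,s)\in W^2: s\equiv\sigma(t)\bmod p^2\}.
\]
Every $t\in W$ has the form $a^p+pb$ with $a,b\in W$, and then $\sigma(t)\equiv a^{p^2}+pb^p\bmod p^2$. Hence
\[
H=\{(a^p+pb,\ a^{p^2}+pb^p+p^2c): a,b,c\in W\},
\]
so $H$ is definable without $\sigma$. When $\sigma$ is available, the coset $(t,s)+H$ is coded by the two balls $t+W$ and $s-\sigma(t)+p^2W$. We will see that without $\sigma$ a suitable coset has no geometric code.

Call $Y\subseteq K^2$ \emph{polynomially convex} if $Y=\{w\in K^2:P(w)\in W\text{ for all }P\in\mathcal P\}$ for some set $\mathcal P$ of polynomials over $K$. This class is closed under intersections. It contains the zero set of each polynomial $P$, as one sees by taking $\mathcal P=KP$.

\begin{lemma}\label{lem:notconvex}
No subgroup $H_0$ of finite index in $H$ is polynomially convex.
\end{lemma}

\begin{proof}
For $(t,s)\in H$ put $r=(s-t^p)/p$, so that $r\equiv\delta(t)\bmod p$. By Lemma \ref{lem:delta}, the map $(t,s)\mapsto(\res t,\res r)$ is a homomorphism from $H$ onto an algebraic group whose underlying variety is $k^2$. Finitely many translates of the image of $H_0$ cover this irreducible variety, so that image is Zariski dense.

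Let $P$ be a polynomial over $K$ with $P(H_0)\subseteq W$, and put $Q(t,r)=P(t,t^p+pr)$. Suppose that $Q\notin W[t,r]$. Then for some $j>0$ the polynomial $p^jQ$ has coefficients in $W$ and non-zero reduction modulo $p$. This reduction vanishes on the image of $H_0$, which is impossible. So $Q\in W[t,r]$, and $P(0,p)=Q(0,1)\in W$. But $(0,p)\notin H$.
\end{proof}

Let $K'$ be the Hahn field over $K$ with monomials $u_1^ru_2^s$, where $r,s\in\Q$, ordered lexicographically so that $u_1$ and $u_2$ are infinitely large. Let $\cO'$ consist of the series in which every infinitely large monomial has coefficient $0$ and the constant coefficient lies in $W$. Then $(K',\cO')$ is henselian and unramified, with residue field $\mathbb F_p^{\alg}$, and its value group is the $\Z$-group $\Q^2\times\Z$. By the Ax--Kochen--Ershov theorem for unramified henselian fields with perfect residue field (see \cite{vdD14}), $K'$ is an elementary extension of $K$.

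For $w=(w_1,w_2)\in K^2$ define
\[
\tau_w\Bigl(\sum h_{rs}u_1^ru_2^s\Bigr)=\sum h_{rs}u_1^ru_2^s\,(1+w_1u_1^{-1})^r(1+w_2u_2^{-1})^s,
\]
expanding the powers by the binomial series. By Neumann's lemma on Hahn series, this is well defined and each monomial receives only finitely many contributions. The map $\tau_w$ is a $K$-algebra homomorphism that preserves leading terms, and $\tau_w\tau_{w'}=\tau_{w+w'}$. So $\tau_w$ is an automorphism of the valued field $K'$ over $K$. It sends $u=(u_1,u_2)$ to $u+w$.

\begin{lemma}\label{lem:convex}
For every geometric tuple $d$ of $K'$, the group $\{w\in K^2:\tau_w(d)=d\}$ is polynomially convex.
\end{lemma}

\begin{proof}
For $h\in K'$, each coefficient of $\tau_w(h)$ is a polynomial in $w$ over $K$. Moreover, the supports of the series $\tau_w(h)$ all lie in one set that is itself the support of a Hahn series. It follows that each coefficient of a finite sum $\sum_ih_i'\tau_w(h_i)$, with $h_i,h_i'\in K'$, is a polynomial in $w$. So the set of $w$ for which such a sum is zero is polynomially convex. By the definition of $\cO'$, so is the set of $w$ for which the sum lies in $\cO'$.

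The first observation handles the coordinates of $d$ in the field sort. A lattice $g(\cO')^n$ is fixed by $\tau_w$ exactly when all entries of $g^{-1}\tau_w(g)$ and of $\tau_w(g^{-1})g$ lie in $\cO'$. The second observation handles these conditions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $e$ be the class of $u$ in $(K')^2/H(K')$. For $w\in K^2$ we have $\tau_w(e)=e$ if and only if $w\in H$. Suppose that $d$ is a finite geometric tuple from $\acl^{\eq}(Ke)$ with $e\in\dcl^{\eq}(Kd)$. Since $K'$ is a model, $d$ is a geometric tuple of $K'$. Let $H_0=\{w\in K^2:\tau_w(d)=d\}$.

As $e\in\dcl^{\eq}(Kd)$, we have $H_0\leq H$. As $d$ has finitely many conjugates over $Ke$, the index of $H_0$ in $H$ is finite. By Lemma \ref{lem:convex}, $H_0$ is polynomially convex. This contradicts Lemma \ref{lem:notconvex}.
\end{proof}

\end{document}
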